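\documentclass[12pt]{amsart}

\usepackage{amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\conju}{conj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

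\begin{document}

\title[Positively curved submersions from $\CP^2\times\CP^2$]{Positive curvature and Riemannian submersions on $\CP^2\times\CP^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a metric of positive sectional curvature on $\CP^2\times\CP^2$ for which the projections onto both factors are Riemannian submersions.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Closed manifolds of positive sectional curvature are scarce, and most of the classical ones were found as bases of Riemannian submersions \cite{Zi}. Much less is known about which of them can be total spaces. For a long time the expected answer was the following, due to Petersen and Wilhelm.

\begin{conjecture}
If $M^{n+k}$ is closed and positively curved, and $M^{n+k}\to B^n$ is a Riemannian submersion with $n>0$, then $k<n$.
\end{conjecture}

Gonz\'alez-\'Alvaro and Guijarro \cite{GG} proved that $k\leq (\pi/\conju(B)-1)(n-1)$ when $\sec_M\geq 1$, where $\conju(B)$ is the conjugate radius of the base. Amann and Kennard \cite{AK}, and Gonz\'alez-\'Alvaro and Radeschi \cite{GR}, showed that the conjecture holds, for topological reasons, on all the positively curved manifolds known at the time.

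The situation changed when Brendle and Hung \cite{BH} found positive curvature on $S^2\times S^2$; see \cite{GFL1,GFL2,Ot} for some further examples. Counterexamples to the conjecture were then given for $k=n=2$ by Cavenaghi, Georgiev and Speran\c{c}a \cite{CGS} and by Li and Petersen \cite{LP1}, and for $k=n=3,7$ by Li and Petersen \cite{LP2}. Their total spaces are products of two spheres. Our main result is the following.

\begin{theorem}\label{thm:A}
There is a Riemannian metric of positive sectional curvature on $\CP^2\times\CP^2$. It can be chosen so that both projections are Riemannian submersions onto a metric on $\CP^2$ that is arbitrarily $C^\infty$-close to the Fubini--Study metric.
\end{theorem}

\begin{cor}
The Petersen--Wilhelm conjecture fails for $n=4$.
\end{cor}

\begin{cor}
There is a closed, simply connected, positively curved $8$-manifold with $b_4=3$ and Euler characteristic $9$.
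\end{cor}

To our knowledge $\CP^2\times\CP^2$ was not known to admit positive curvature, with or without the condition on the projections. In all the earlier examples that we know of, every Betti number is at most two. Theorem \ref{thm:A} does not address whether $k$ is bounded by some other function of $n$.

The diagonal action of $\SU(3)$ on $\CP^2\times\CP^2$ has cohomogeneity one, so by Verdiani's classification \cite{Ve} it preserves no positively curved metric. The first half of the proof finds an invariant metric with very few flat planes.

\begin{theorem}\label{thm:B}
There is an $\SU(3)$-invariant metric with $\sec\geq0$ on $\CP^2\times\CP^2$ whose planes of zero curvature are exactly the tangent planes of the tori $\gamma\times\gamma$, where $\gamma$ is a closed Fubini--Study geodesic. Both projections are Riemannian submersions for this metric.
\end{theorem}

We begin with a Cheeger deformation of the product metric, which has two families of flat tori. One family lies in a hypersurface. We remove it by changing the second fundamental form of that hypersurface, and this proves Theorem \ref{thm:B}. On the remaining tori $\gamma\times\gamma$, a second perturbation creates curvature proportional to $\lambda_1^2+\lambda_2^2$, for two functions $\lambda_1,\lambda_2$ on the space of geodesics. These functions have common zeros. We deal with them by deforming with a metric on $\SU(3)$ that is not bi-invariant. The flats survive, but now drift through the space of geodesics according to Euler's equation, and the drift can be chosen so that $\lambda_1^2$ is strictly convex along it at every common zero. A last correction turns this convexity into curvature.

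The general scheme, a Cheeger deformation \cite{Ch,Mu} followed by a perturbation that is minimized transversally to the flat planes, is that of \cite{BH}; variations along flats were studied earlier in \cite{BDS,St}. Our description of the flat planes follows the one for $S^7\times S^7$ in \cite{LP2}, where a second order gain given by a sum of two squares also appears. The determinant term of the Gauss equation is used as a source of curvature in \cite{Ot}, there in the direction of a short circle. A proof for $S^2\times S^2$ using only second variations, from an anisotropic background metric, is given in \cite{SV}.

Section \ref{sec:prelim} contains the general facts on deformations that we need, and Section \ref{sec:zero} describes the initial metric. Theorems \ref{thm:B} and \ref{thm:A} are proved in Sections \ref{sec:B} and \ref{sec:A}.

\section{Deformations and flats}\label{sec:prelim}

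\subsection{Curvature in terms of covectors}
We describe a metric on $M$ by its \emph{cometric} $C$, the induced inner product on $T^*M$, and write $C\al$ for the vector dual to a covector $\al$. A map $\pi:(M,C)\to(B,\bar C)$ is a Riemannian submersion exactly when $C(\pi^*\al,\pi^*\al)=\bar C(\al,\al)$ for all $\al$. Put
\[
\kappa_C(\al,\beta)=R(C\al,C\beta,C\beta,C\al),
\]
the unnormalized sectional curvature. Once a reference cometric $C_0$ is fixed, evaluation on $C_0$-orthonormal pairs makes $\kappa_C$ a function on the Grassmann bundle $\calG$ of $2$-planes in $T^*M$. It depends smoothly on the $2$-jet of $C$. We write $X\odot Y=X\otimes Y+Y\otimes X$.

A \emph{flat} is a totally geodesic immersion $f:\R^2\to M$ whose induced metric has constant coefficients in the coordinates $(t_1,t_2)$. The \emph{covectors of $f$} are the duals $\al_1,\al_2$ of $\partial_1f,\partial_2f$.

\subsection{Deforming along a group action}\label{sub:cheeger}
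Let a compact group $G$ act on $M$, and fix an $\Ad$-invariant inner product on its Lie algebra $\frg$. Denote by $K_Z$ the action field of $Z\in\frg$. The \emph{momentum} $m(\al)\in\frg$ of a covector is defined by $\ip{m(\al)}{Z}=\al(K_Z)$. For a positive definite symmetric map $\Phi:\frg\to\frg$ let
\[
Q_\Phi(\al,\beta)=\ip{\Phi m(\al)}{m(\beta)},
\]
and write $Q_T$ when $\Phi$ is multiplication by a number $T>0$.

Give $G$ the right-invariant metric whose cometric at the identity is $\Phi$. Given any metric $g$ on $M$, with cometric $C$, give $M\times G$ the metric for which the two factors are orthogonal and $M\times\{\phi\}$ carries $\phi^*g$. The map
\[
\Pi:M\times G\to M,\qquad \Pi(p,\phi)=\phi p,
\]
satisfies $\Pi^*\al=(\phi^*\al,m(\al))$ in the right trivialization of $T^*G$. Hence it is a Riemannian submersion onto $(M,C+Q_\Phi)$. If $C$ is $G$-invariant, then $M\times G$ is a Riemannian product.

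\begin{lem}\label{lem:cheeger}
Suppose that $C$ is $G$-invariant.
\begin{enumerate}[\rm(a)]
\item We have $\kappa_{C+Q_\Phi}(\al,\beta)\geq\kappa_C(\al,\beta)+\kappa_\Phi(m(\al),m(\beta))$, where $\kappa_\Phi$ is the curvature of $G$. For $\Phi=T$ the last term is $\frac{T^3}{4}|[m(\al),m(\beta)]|^2$.
\item If $[m(\al),m(\beta)]=0$, then for every unit vector $Z\in\frg$,
\[
\kappa_{C+Q_T}(\al,\beta)\geq\kappa_C(\al,\beta)+\frac34\,\frac{dK_Z^\flat(C\al,C\beta)^2}{|K_Z|^2+1/T},
\]
where $K_Z^\flat$ and $|K_Z|$ refer to $C$.
\end{enumerate}
\end{lem}

\begin{proof}
The horizontal lifts at $(p,e)$ are $X=(C\al,\Phi m(\al))$ and $Y=(C\beta,\Phi m(\beta))$. O'Neill's formula \cite{ON} adds $\frac34|[X,Y]^v|^2$ to their curvature in the product, which gives (a). For (b), the vertical Killing field $W=(K_Z,-\phi Z)$ has squared length $|K_Z|^2+1/T$, and $\ip{[X,Y]}{W}=-dW^\flat(X,Y)$. The contribution of $G$ to the last expression is a multiple of $\ip{Z}{[m(\al),m(\beta)]}=0$.
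\end{proof}

\begin{lem}\label{lem:flats}
Suppose that $C$ is $G$-invariant, and let $f$ be a flat of $C$ whose covectors have constant momenta $m_1,m_2$. Assume one of the following.
\begin{enumerate}[\rm(a)]
\item $\Phi=T$ and $[m_1,m_2]=0$. In this case put $\phi=\exp T(t_1m_1+t_2m_2)$.
\item $m_1=m_2=\xi$. In this case put $\phi=c(t_1+t_2)$, where $c$ is the geodesic of $G$ with $c(0)=e$ and $c'(0)=\Phi\xi$.
\end{enumerate}
Then $\hat f=(f,\phi)$ is a horizontal flat of $M\times G$, and $\phi f$ is a flat of $C+Q_\Phi$ with covectors $(\phi^{-1})^*\al_i$. In case {\rm(b)} both of them have momentum $\xi(t_1+t_2)$, where
\begin{equation}\label{eq:euler}
\xi'(t)=[\Phi\xi(t),\xi(t)],\qquad \xi(0)=\xi .
\end{equation}
\end{lem}

\begin{proof}
The map $\hat f$ sends straight lines to geodesics and induces a constant metric. Right translations are isometries of $G$, so in case (b) Noether's theorem gives $c'c^{-1}=\Phi\Ad_c\xi$. Thus $\xi(t)=\Ad_{c(t)}\xi$ satisfies \eqref{eq:euler}. In both cases the dual of $\partial_i\hat f$ is $(\al_i,\Ad_\phi m_i)=\Pi^*\big((\phi^{-1})^*\al_i\big)$. So $\hat f$ is horizontal, and the rest follows because horizontal geodesics project to geodesics.
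\end{proof}

\subsection{Variations along a flat}
For a symmetric tensor $(h_{ij})$ on $\R^2$ let
\[
L(h_{ij})=\partial_1\partial_2h_{12}-\tfrac12\partial_2^2h_{11}-\tfrac12\partial_1^2h_{22}.
\]
This is the linearization of $R(\partial_1,\partial_2,\partial_2,\partial_1)$ at a constant metric, and it vanishes on tensors of the form $\partial_i\zeta_j+\partial_j\zeta_i$. If $f$ is a flat of $g$, the Gauss equation shows that the first variation of $R(\partial_1f,\partial_2f,\partial_2f,\partial_1f)$ along $g+\eps h$ is $L(f^*h)$. If moreover the curvature is nonnegative on nearby planes, moving the two vectors has no first order effect. In that case
\begin{equation}\label{eq:first}
\frac{d}{d\eps}\Big|_{\eps=0}\kappa_{C+\eps D}(\al_1,\al_2)=-L\big(D(\al_i,\al_j)\big).
\end{equation}

At second order, moving the plane usually lowers the curvature. The next lemma, which is local, describes a case where it does not. Abbreviate $\partial_if$ to $\partial_i$, and let $S_{ij}$ be the first variation of $\nabla_{\partial_i}\partial_j$ along $g+\eps h$:
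\begin{equation}\label{eq:S}
2\ip{S_{ij}}{\nu}=(\nabla_{\partial_i}h)(\partial_j,\nu)+(\nabla_{\partial_j}h)(\partial_i,\nu)-(\nabla_\nu h)(\partial_i,\partial_j).
\end{equation}

\begin{lem}\label{lem:noloss}
Let $(N,g)$ have $\sec\geq0$, let $\mathfrak k$ be a space of Killing fields that spans every tangent space, and let $f$ be a flat. Let $g_\eps=g+\eps h+\eps^2h_2+O(\eps^3)$ be a smooth family of metrics. Assume that
\begin{enumerate}[\rm(i)]
\item $f^*h=0$;
\item the fields $S_{ij}$ are parallel along $f$;
\item $L(\ip{S_{ij}}{\nu})=0$ for every $\nu\in\mathfrak k$.
\end{enumerate}
If the pair $(X_\eps,Y_\eps)$, together with its base point, is within $O(\eps)$ of $(\partial_1,\partial_2)$ at a point of the flat, then
\[
R_{g_\eps}(X_\eps,Y_\eps,Y_\eps,X_\eps)\geq\eps^2\big(L(f^*h_2)+|S_{12}|^2-\ip{S_{11}}{S_{22}}\big)-O(|\eps|^3).
\]
\end{lem}

\begin{proof}
Expand $R_{g_\eps}(X,Y,Y,X)=R_0+\eps R_1+\eps^2R_2+O(\eps^3)$ as a function of the pair $(X,Y)$. By (i) the $S_{ij}$ are normal to $f$, and the second fundamental form of $f$ for $g_\eps$ is $\eps S+O(\eps^2)$. By the Gauss equation, at $(\partial_1,\partial_2)$ we have $R_1=0$, and $R_2$ is the coefficient in the statement. Since $R_0\geq0$, it is enough to show that $dR_1=0$ at this pair.

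Changing the basis of the tangent plane of $f$ keeps $R_1=0$. Tilting either vector in a normal direction has no first order effect on $R_1$, by the Codazzi equation and (ii). It remains to move the base point, and we do so with the flow of some $\nu\in\mathfrak k$. This flow takes flats to flats, so the corresponding derivative of $R_1$ is $L(f^*\mathcal L_\nu h)$. With $\zeta_i=h(\nu,\partial_i)$, equation \eqref{eq:S} gives
\[
(\mathcal L_\nu h)(\partial_i,\partial_j)=-2\ip{S_{ij}}{\nu}+\partial_i\zeta_j+\partial_j\zeta_i .
\]
Therefore this derivative vanishes by (iii).
\end{proof}

Finally we recall the transversal minimization of \cite{BH}. Let $\calZ\subset\calG$ be a compact submanifold and $\kappa_\eps$ a smooth family of functions on $\calG$. Suppose that $\kappa_0\geq c\dist(\cdot,\calZ)^2$ near $\calZ$ for some $c>0$, and that $\kappa_0$ and $\partial_\eps\kappa_\eps|_{\eps=0}$ vanish on $\calZ$. For $\sigma\in\calZ$ define the \emph{reduced second variation}
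\[
V(\sigma)=\min_{v\perp T_\sigma\calZ}\ \lim_{\eps\to0}\eps^{-2}\kappa_\eps(\exp_\sigma\eps v).
\]
It is the Schur complement of a positive definite block in the quadratic Taylor polynomial of $\kappa$ in the variables $(v,\eps)$. It therefore depends continuously on $\sigma$ and on any additional parameters, and Taylor's theorem gives the following.

\begin{lem}\label{lem:schur}
If $V>0$ on $\calZ$, then $\kappa_\eps>0$ on a fixed neighborhood of $\calZ$ for all small $\eps\neq0$.\qed
\end{lem}

\section{The planes of zero curvature}\label{sec:zero}

From now on $M=\CP^2\times\CP^2$, and $C_0$ is the product of the Fubini--Study cometrics with $1\leq\sec\leq4$. We use $C_0$ to identify vectors and covectors. The group $G=\SU(3)$ acts diagonally, and $\ip{A}{A'}=-\frac12\tr AA'$ on $\frg$. We write $K^1_A,K^2_A$ for the components of $K_A$ along the two factors.

\subsection{Two families of flats}
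A tangent vector of $\CP^2$ at $[z]$, with $|z|=1$, is a vector $u\in\C^3$ Hermitian orthogonal to $z$. Its momentum is
\[
m(u)=uz^*-zu^*,\qquad |m(u)|=|u|,
\]
and on $M$ we have $m(u,v)=m(u)+m(v)$. The momenta of unit vectors form the adjoint orbit $\calO$ of $\xi_0=i\diag(1,-1,0)$. The unit vectors with momentum $\xi_0$ are the velocities of $t\mapsto[e^{it}:e^{-it}:0]$. So $\calO$ is the space of oriented closed geodesics of $\CP^2$.

Call a plane \emph{split} if it is spanned by unit covectors $(u,0)$ and $(0,v)$. Suppose that $\xi=m(u)$ and $\zeta=m(v)$ commute. They have simple eigenvalues, so they can be diagonalized together, and there are two possibilities.
\begin{enumerate}[(1)]
\item $\zeta=\pm\xi$. These are the tangent planes of the tori $\gamma\times\gamma$. They form a set $\calZ_1\subset\calG$.
\item Up to signs and the action of $G$, $\xi=\xi_0$ and $\zeta=i\diag(0,-1,1)$. These planes form a set $\calZ_2\subset\calG$. The product of the two geodesics is an orbit of the diagonal torus, so $\calZ_2$ is a single $G$-orbit.
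\end{enumerate}
Let $d_j$ be the distance to $\calZ_j$ in $\calG$.

\begin{prop}\label{prop:zero}
The sets $\calZ_1,\calZ_2$ are disjoint compact submanifolds. For each $T>0$, the function $\kappa_{C_0+Q_T}$ vanishes on them and is bounded below by $c\min(d_1,d_2)^2$ for some $c>0$.
\end{prop}

\begin{proof}
The vanishing follows from Lemma \ref{lem:flats}(a). For $\al_i=(u_i,v_i)$, Lemma \ref{lem:cheeger} gives
\[
\kappa_{C_0+Q_T}(\al_1,\al_2)\geq|u_1\wedge u_2|^2+|v_1\wedge v_2|^2+\tfrac{T^3}{4}\,|[m(\al_1),m(\al_2)]|^2 .
\]
The sum of the first two terms vanishes only on split planes. A nearby plane has a basis $(u,v'),(u',v)$ with $u,v$ unit, $u'\perp u$ and $v'\perp v$, and then this sum equals $|u'|^2+|v'|^2$. So it controls the squared distance to the split planes.

The map $(u,v)\mapsto(m(u),m(v))$ is a submersion from pairs of unit vectors onto $\calO\times\calO$. The commuting pairs form six $G$-orbits, each mapped diffeomorphically onto the first factor. At such a pair, $T_\zeta\calO$ is the orthogonal complement of the centralizer of $\xi$, so $[\xi,\cdot\,]$ is injective on it. Hence the $\calZ_j$ are submanifolds, and on split planes the norm of the bracket controls $\min(d_1,d_2)$. That norm is a Lipschitz function on $\calG$, so the two estimates combine to give the claim.
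\end{proof}

\subsection{Mixed tensors}
Call a symmetric tensor $D$ on $T^*M$ \emph{mixed} if $D(\al,\al)=0$ whenever $\al$ is pulled back from one of the factors.

\begin{lem}\label{lem:mixed}
If $D$ is mixed and $C_0+Q_\Phi+D$ is positive definite, then both projections are Riemannian submersions from this cometric onto the cometric $|u|^2+\ip{\Phi m(u)}{m(u)}$ of $\CP^2$.
\end{lem}

\begin{proof}
Evaluate on $(u,0)$ and on $(0,u)$.
\end{proof}

Our perturbations are built from action fields and from
\[
F([z],[w])=|z^*w|^2,\qquad E_j=J\nabla_jF\quad(j=1,2),
\]
where $J$ is the complex structure and $\nabla_j$ is the gradient along the $j$-th factor. The function $F$ is the squared cosine of the distance from $[z]$ to $[w]$. Along $\gamma\times\gamma$ each $E_j$ is a multiple of $J\gamma'$, and so
\begin{equation}\label{eq:annihilate}
\al(E_1)=\al(E_2)=0\qquad\text{for every $\al$ in a plane of $\calZ_1$.}
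\end{equation}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

Consider the mixed tensor
\[
D_0=\big(F-\tfrac14\big)\,E_1\odot E_2,
\]
and put $C_s=C_0+sD_0$ for small $s$. The cometrics $C_s+Q_T$ are invariant under $G$, under simultaneous complex conjugation, and under the exchange of the factors.

\subsection{The first family is preserved}

\begin{lem}\label{lem:Z1}
For every unit speed geodesic $\gamma$ of $\CP^2$, the map $(\gamma(t_1),\gamma(t_2))$ is a flat of $C_s$ with covectors $(\gamma',0),(0,\gamma')$. For each $T>0$ there are $c>0$ and a neighborhood $U_1$ of $\calZ_1$ such that, for all small $s$, the function $\kappa_{C_s+Q_T}$ vanishes on $\calZ_1$ and is at least $c\,d_1^2$ on $U_1$.
\end{lem}

\begin{proof}
We may take $\gamma=\RP^1=\{[\cos t:\sin t:0]\}$. The group generated by complex conjugation and $\diag(-1,-1,1)$ fixes $\gamma\times\gamma$ pointwise and fixes no nonzero normal vector. So this torus is totally geodesic for $C_s$. By \eqref{eq:annihilate}, $C_s$ and $C_0$ assign the same dual vectors to $(\gamma',0)$ and $(0,\gamma')$. This proves the first assertion, and by Lemma \ref{lem:flats} the function $\kappa_{C_s+Q_T}$ vanishes on $\calZ_1$.

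At a plane of $\calZ_1$ tangent to this torus, the vectors of $T\calG$ fixed by the same group are tangent to $\calZ_1$. Hence the differential of $\kappa_{C_s+Q_T}$ vanishes there as well. It follows that $\kappa_{C_s+Q_T}-\kappa_{C_0+Q_T}=O(|s|\,d_1^2)$, and Proposition \ref{prop:zero} finishes the proof.
\end{proof}

\subsection{The second family is removed}
Let $\rho=\diag(1,-1,1)$. For $0<\theta<\pi/4$ put
\[
x=(\cos\theta,\sin\theta,0),\qquad x^\perp=(-\sin\theta,\cos\theta,0),\qquad p(\theta)=([x],[\rho x]).
\]
Complex conjugation and the map $([z],[w])\mapsto([\rho w],[\rho z])$ generate a group $\Gamma\cong\mathbb Z_2^2$ of isometries that fixes every $p(\theta)$. At $p(\theta)$ consider the covectors
\begin{gather*}
\al=(iu,i\rho u),\qquad \beta=(iv,-i\rho v),\\
u=\frac{x^\perp}{\sin2\theta}+\frac{a\,e_3}{\cos\theta},\qquad
v=\frac{x^\perp}{\cos2\theta}+\frac{b\,e_3}{\sin\theta},
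\end{gather*}
where $a,b\in\R$, and let $\sigma(\theta,a,b)$ be their span. Their momenta are
\[
m(\al)=2i\begin{pmatrix}-1&0&a\\0&1&0\\a&0&0\end{pmatrix},\qquad
m(\beta)=2i\begin{pmatrix}0&1&0\\1&0&b\\0&b&0\end{pmatrix}.
\]
These do not depend on $\theta$, and
\begin{equation}\label{eq:bracket}
|[m(\al),m(\beta)]|^2=16\big((ab-2)^2+(a-b)^2\big).
\end{equation}
For $a=b=\sqrt2$ the momenta commute, and $u\wedge v=\delta\,x^\perp\wedge e_3$, where
\[
\delta=\frac{\sqrt2\,\cos3\theta}{\sin\theta\cos\theta\sin2\theta\cos2\theta}=-16\sqrt2\,r+O(r^2),\qquad r=\theta-\frac\pi6 .
\]
So $\sigma_0=\sigma(\pi/6,\sqrt2,\sqrt2)$ is split. Its momenta commute and are linearly independent, and therefore $\sigma_0\in\calZ_2$.

\begin{lem}\label{lem:curve}
Let $a=b=\sqrt2$ and $\bar s=-2\sqrt3\,s$. Then $\kappa_{C_s+Q_4}(\al,\beta)$ vanishes to second order at $(r,s)=(0,0)$, and
\[
\kappa_{C_s+Q_4}(\al,\beta)\geq7168\,r^2-96\,r\bar s+\tfrac38\,\bar s^2-O(|r|^3+|s|^3).
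\]
The quadratic form on the right is positive definite.
\end{lem}

\begin{proof}
First let $s=0$. We have $\kappa_{C_0}(\al,\beta)=2\delta^2$. Apply Lemma \ref{lem:cheeger}(b) to the real matrix $Z$ with $Ze_1=0$, $Ze_2=e_3$, $Ze_3=-e_2$. Here $|K_Z|^2=2\sin^2\theta$ and
\[
dK_Z^\flat(\al,\beta)=2\ip{Zu}{v}-2\ip{Z\rho u}{\rho v}=4\delta\cos\theta .
\]
Therefore
\begin{equation}\label{eq:stiff}
\kappa_{C_0+Q_4}(\al,\beta)\geq\Big(2+\frac{12\cos^2\theta}{2\sin^2\theta+1/4}\Big)\delta^2=7168\,r^2+O(r^3).
\end{equation}

We find the dependence on $s$ from the Gauss equation of the orbits. The points $p(\theta)$ all have the same isotropy group $H=\{\diag(z,z,z^{-2})\}$, and their orbits are the hypersurfaces $F=\cos^22\theta$. Regard $\theta$ as a $G$-invariant function. Both $Q_4$ and $D_0$ annihilate $d\theta$. So for every $s$ the curve $p(\theta)$ is orthogonal to the orbits and has speed $\sqrt2$, and the duals of $\al,\beta$ are tangent to the orbits.

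Momentum identifies the cotangent space of each orbit with $\mathfrak h^\perp$. Let $c=c(r,s)$ be the cometric of the orbit, as an inner product on this fixed space. On dual vectors the second fundamental form is $\pm\partial_rc/(2\sqrt2)$. Hence
\begin{equation}\label{eq:gauss}
\kappa_{C_s+Q_4}(\al,\beta)=\kappa^{\rm orb}(c)-\tfrac18\big(\partial_rc_{\al\al}\,\partial_rc_{\beta\beta}-(\partial_rc_{\al\beta})^2\big),
\end{equation}
where $\kappa^{\rm orb}(c)$ is the curvature of $(G/H,c)$ on the fixed covectors $m(\al),m(\beta)$.

By symmetry $c_{\al\beta}=0$, and the contribution of $Q_4$ is constant. Next,
\begin{align*}
C_0(\al,\al)&=\frac{2}{\sin^22\theta}+\frac{4}{\cos^2\theta}=8+32\,r^2+O(r^3),\\
C_0(\beta,\beta)&=\frac{2}{\cos^22\theta}+\frac{4}{\sin^2\theta}=24+480\,r^2+O(r^3).
\end{align*}
At $p(\theta)$ we have $E_1=-\sin4\theta\,(ix^\perp,0)$ and $E_2=-\sin4\theta\,(0,i\rho x^\perp)$. At $r=0$ this gives $\al(E_1)\al(E_2)=1$ and $\beta(E_1)\beta(E_2)=-3$. Since $F-\frac14=-\sqrt3\,r+O(r^2)$, up to terms of second order
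\begin{equation}\label{eq:cprime}
\partial_rc_{\al\al}=64\,r+\bar s,\qquad \partial_rc_{\beta\beta}=960\,r-3\bar s .
\end{equation}

We claim that $c(0,0)$ is a critical point of $\kappa^{\rm orb}$ among invariant cometrics. By Lemma \ref{lem:flats}(a), the dual of $\sigma_0$ is tangent to a flat of $C_0+Q_4$ whose image is an orbit of a maximal torus of $G$. The ambient curvature has a minimum at this plane, and the second fundamental form of the hypersurface vanishes on it. By the Gauss equation, moving the two dual vectors has no first order effect on the curvature of the hypersurface. With the vectors fixed, the first variation of that curvature equals the first variation of the intrinsic curvature of the torus. This is zero, because an orbit of a torus is flat in every invariant metric. The claim follows.

Now $c(r,s)-c(r,0)=O(|rs|)$, so the claim shows that $\kappa^{\rm orb}(c(r,s))-\kappa^{\rm orb}(c(r,0))$ is of third order. By \eqref{eq:gauss} and \eqref{eq:cprime},
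\[
\kappa_{C_s+Q_4}(\al,\beta)-\kappa_{C_0+Q_4}(\al,\beta)=-96\,r\bar s+\tfrac38\,\bar s^2+O(|r|^3+|s|^3).
\]
The function $\kappa_{C_0+Q_4}(\al,\beta)$ is nonnegative and vanishes at $r=0$, so together with \eqref{eq:stiff} this proves the first two assertions. Finally, $7168\cdot\frac38=2688>2304=48^2$.
\end{proof}

\begin{prop}\label{prop:Z2}
There are $T>4$ and a neighborhood $U_2$ of $\calZ_2$ such that $\kappa_{C_s+Q_T}>0$ on $U_2$ for all small $s\neq0$.
\end{prop}

\begin{proof}
Consider on $\calG\times\R$ the functions $\kappa_{C_s+Q_4}(\sigma)$ and $|[m(\al_1),m(\al_2)]|^2$, where $\al_1,\al_2$ is an orthonormal basis of $\sigma$. By Proposition \ref{prop:zero} and Lemma \ref{lem:curve}, both vanish to second order at $(\sigma_0,0)$. They are $G$-invariant, so their Hessians $\mathcal H$ and $\mathcal B\geq0$ descend to
\[
W=(T_{\sigma_0}\calG/T_{\sigma_0}\calZ_2)\oplus\R .
\]
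Write $W=W^\Gamma\oplus W'$, where $W'$ is the sum of the nontrivial isotypic components of $\Gamma$. This splitting is orthogonal for both Hessians. On $W'$ we have $\mathcal H>0$ by Proposition \ref{prop:zero}.

The curve $p(\theta)$ is transverse to the orbits. So $W^\Gamma$ is spanned by $\partial_s$ and by the variations of $\sigma_0$ through $\Gamma$-invariant planes over this curve. The covectors $\al$ and $\beta$ lie in two different isotypic components of $T^*_{p(\theta)}M$, each of dimension two. Hence the invariant planes near $\sigma_0$ are the $\sigma(\theta,a,b)$, and $W^\Gamma$ is spanned by $\partial_\theta,\partial_a,\partial_b,\partial_s$. By \eqref{eq:bracket}, the kernel of $\mathcal B$ in $W^\Gamma$ is spanned by $\partial_\theta$ and $\partial_s$. On this kernel $\mathcal H>0$ by Lemma \ref{lem:curve}.

It follows that $\mathcal H+\Lambda\mathcal B$ is positive definite on $W$ for some $\Lambda>0$. Choose $T$ with $(T-4)^3\geq4\Lambda$, and apply Lemma \ref{lem:cheeger}(a) to $C_s+Q_T=(C_s+Q_4)+Q_{T-4}$. Since $\calZ_2$ is one orbit, we obtain $\kappa_{C_s+Q_T}\geq c\,(d_2^2+s^2)$ near $\calZ_2\times\{0\}$, for some $c>0$.
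\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $T$ as in Proposition \ref{prop:Z2}. Outside $U_1\cup U_2$ the function $\kappa_{C_0+Q_T}$ has a positive lower bound, and positivity there persists for small $s$. By Lemma \ref{lem:Z1} and Proposition \ref{prop:Z2}, for small $s\neq0$ the function $\kappa_{C_s+Q_T}$ is nonnegative and vanishes exactly on $\calZ_1$. The dual planes are tangent to the tori $\gamma\times\gamma$, because the one-parameter group generated by the momentum of $\gamma$ translates $\gamma$ along itself. The projections are Riemannian submersions by Lemma \ref{lem:mixed}.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

\subsection{A flow on the space of geodesics}
Let
\[
A_1=i\begin{pmatrix}4&0&0\\0&1&0\\0&0&-5\end{pmatrix},\qquad
A_2=i\begin{pmatrix}1&1&1\\1&-1&1\\1&1&0\end{pmatrix},\qquad
\lambda_j(\xi)=\ip{A_j}{\xi}.
\]

\begin{lem}\label{lem:drift}
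There are a symmetric map $\Psi:\frg\to\frg$ and a number $\eta>0$ such that the vector field $\calX(\xi)=[\Psi\xi,\xi]$ satisfies
\[
\lambda_1^2+\lambda_2^2+\eta\,\calX\calX(\lambda_1^2)>0\qquad\text{on }\calO.
\]
\end{lem}

\begin{proof}
Let $q$ be the average of the quadratic form $\lambda_2^2$ under the circle $\Ad_{\exp tA_1}$. This circle rotates the three entries of $\xi$ above the diagonal with the distinct frequencies $3,6,9$. So $q(\xi)=0$ forces $\xi$ to be diagonal and orthogonal to $A_2$. If also $\lambda_1(\xi)=0$, then $\xi=0$. Thus $q>0$ on $\calO\cap\{\lambda_1=0\}$.

For any symmetric $\Psi$,
\[
\calX\lambda_1=-\ip{\Psi\xi}{[A_1,\xi]},
\]
which is $-\frac12$ times the derivative of the quadratic form $\ip{\Psi\xi}{\xi}$ along the circle. Every quadratic form with average zero is such a derivative. So we can choose $\Psi$ with $\calX\lambda_1=q-\lambda_2^2$. At the common zeros of $\lambda_1$ and $\lambda_2$ in $\calO$ we then have $\calX\calX(\lambda_1^2)=2q^2>0$. Since $\calO$ is compact, every small $\eta>0$ works.
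\end{proof}

\subsection{A second order gain}
Define the mixed tensors
\begin{gather*}
D_1=K^1_{A_1}\odot E_2+K^2_{A_2}\odot E_1,\\
D_2=-4F\,K^1_{A_1}\odot K^2_{A_2},\qquad D_3=-K^1_{A_1}\odot K^2_{A_1}.
\end{gather*}

\begin{prop}\label{prop:gain}
Let $T>0$, and let $\sigma\in\calZ_1$ be tangent to $\gamma\times\gamma$, where $\gamma$ has momentum $\xi$. If $\sigma_\eps\in\calG$ is within $O(\eps)$ of $\sigma$, then
\[
\kappa_{C_0+Q_T-\eps D_1+\eps^2D_2}(\sigma_\eps)\geq\eps^2\big(\lambda_1(\xi)^2+\lambda_2(\xi)^2\big)-O(|\eps|^3).
\]
\end{prop}

\begin{proof}
Write $\lambda_j$ for the constants $\lambda_j(\xi)$. Apply the construction of Section \ref{sub:cheeger} with $\Phi=T$ to the cometric $C_0-\eps D_1+\eps^2D_2$. Its metric is
\[
g_0+\eps D_1+\eps^2(D_1^2-D_2)+O(\eps^3),
\]
where $D_1^2(X,X)=|D_1X|^2$. We obtain metrics $\hat g_\eps$ on $M\times G$. The metric $\hat g_0$ is a nonnegatively curved product, with the horizontal flat
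\[
\hat f(t_1,t_2)=\big(\gamma(t_1),\gamma(t_2),\exp(T(t_1+t_2)\xi)\big).
\]
This flat projects onto all of $\gamma\times\gamma$. A suitable orthonormal basis of $\sigma_\eps$ therefore has duals whose horizontal lifts are within $O(\eps)$ of $(\partial_1,\partial_2)$ at a point of $\hat f$. By O'Neill's formula it suffices to prove the estimate for such pairs in $(M\times G,\hat g_\eps)$. We will apply Lemma \ref{lem:noloss} after a change of coordinates.

Let $\omega_j=E_j^\flat$. The first variation of $\hat g_\eps$ is $h=\ell_1\odot\omega_2+\ell_2\odot\omega_1$, where $\ell_j$ is the one-form dual, on $M\times\{\phi\}$, to $K^j_{\Ad_{\phi^{-1}}A_j}$. Along $\hat f$ we have $\Ad_\phi\xi=\xi$, so
\[
\hat f^*\ell_j=\lambda_j\,dt_j,\qquad \hat f^*\omega_j=0,\qquad \hat f^*h=0 .
\]
For a product $\ell\odot\omega$ with $\hat f^*\ell$ constant and $\hat f^*\omega=0$, equation \eqref{eq:S} becomes
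\begin{equation}\label{eq:Sproduct}
2\ip{S_{ij}}{\nu}=\ell(\partial_i)\,d\omega(\partial_j,\nu)+\ell(\partial_j)\,d\omega(\partial_i,\nu).
\end{equation}
Let $\CP^1$ be the projective line containing $\gamma$. The forms $\omega_j$ are pulled back from $M$ and are invariant under the reflection in this line. So the $S_{ij}$ are tangent to $\CP^1\times\CP^1$.

On the $j$-th copy of $\CP^1$ use Fermi coordinates $(t_j,y_j)$ along $\gamma$. The metric is $\cos^2(2y_j)\,dt_j^2+dy_j^2$, and $N_j=\partial_{y_j}$ equals $J\gamma'$ along $\gamma$. With $\psi=2(t_1-t_2)$, the spherical law of cosines gives
\[
2F-1=\cos2y_1\cos2y_2\cos\psi+\sin2y_1\sin2y_2 .
\]
Hence, up to terms of second order in $y$,
\begin{equation}\label{eq:omega}
\begin{aligned}
\omega_1&=-\sin\psi\,dy_1+2(y_1\cos\psi-y_2)\,dt_1,\\
\omega_2&=\phantom{-}\sin\psi\,dy_2+2(y_2\cos\psi-y_1)\,dt_2 .
\end{aligned}
\end{equation}
Substituting in \eqref{eq:Sproduct} we find
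\begin{gather*}
S_{11}=2\lambda_1\cos\psi\,N_2,\qquad S_{22}=2\lambda_2\cos\psi\,N_1,\\
S_{12}=\lambda_1N_1+\lambda_2N_2-2\cos\psi\,(\lambda_2N_1+\lambda_1N_2).
\end{gather*}

The oscillating terms can be removed by moving the flat. Take a local vector field $Y$ that along $\CP^1\times\CP^1\times G$ equals
\[
Y=\tfrac12\cos\psi\,(\lambda_2N_1+\lambda_1N_2),
\]
and replace $\hat g_\eps$ by its pullback under the time $\eps$ flow of $Y$. This moves pairs of vectors by $O(\eps)$. The new first variation $h+\mathcal L_Y\hat g_0$ still pulls back to zero on $\hat f$, because $Y$ is normal to it. The fields $S_{ij}$ change by $\nabla_{\partial_i}\nabla_{\partial_j}Y+R(Y,\partial_i)\partial_j$. The $N_j$ are parallel along $\hat f$ and $\CP^1$ has curvature $4$, so the new fields are
\[
S_{11}=S_{22}=0,\qquad S_{12}=\lambda_1N_1+\lambda_2N_2 .
\]
They are parallel. Let $\mathfrak k$ consist of the sums of Killing fields of the three factors. For $\nu\in\mathfrak k$ the function $\ip{N_j}{\nu}$ depends only on $t_j$, so $L(\ip{S_{ij}}{\nu})=\partial_1\partial_2\ip{S_{12}}{\nu}=0$. All the hypotheses of Lemma \ref{lem:noloss} hold.

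It remains to show that $L(\hat f^*h_2)=0$. The tensor $\hat f^*h_2$ is the coefficient of $\eps^2$ in the metric that the original $\hat g_\eps$ induces on the displaced surface
\[
y_1=\tfrac\eps2\lambda_2\cos\psi,\qquad y_2=\tfrac\eps2\lambda_1\cos\psi .
\]
Because $\hat f^*\omega_j=0$, only the values of the $\ell_j$ on $\hat f$ enter, and the components of $\hat f^*h_2$ depend on $\psi$ alone. For such a tensor,
\[
L(\hat f^*h_2)=-2\,\frac{d^2}{d\psi^2}\,h_2(\partial_1+\partial_2,\partial_1+\partial_2).
\]
Put $|\lambda|^2=\lambda_1^2+\lambda_2^2$. By \eqref{eq:omega}, the contributions to $h_2(\partial_1+\partial_2,\partial_1+\partial_2)$ are
\[
\begin{array}{ll}
-|\lambda|^2\cos^2\psi&\text{from }\hat g_0,\\[2pt]
2|\lambda|^2\cos^2\psi-4\lambda_1\lambda_2\cos\psi&\text{from }h,\\[2pt]
|\lambda|^2\sin^2\psi&\text{from }D_1^2,\\[2pt]
4\lambda_1\lambda_2(1+\cos\psi)&\text{from }-D_2 .
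\end{array}
\]
Their sum is constant. Lemma \ref{lem:noloss} now gives the lower bound $\eps^2|S_{12}|^2=\eps^2|\lambda|^2$, up to $O(|\eps|^3)$.
\end{proof}

\subsection{The metric}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Fix $T$ as in Proposition \ref{prop:Z2}, and $\Psi,\eta$ as in Lemma \ref{lem:drift}. For small $s$ and $\tau$ put
\[
C_{s,\tau}=C_s+Q_{T+1+\tau\Psi}=(C_s+Q_T)+Q_{1+\tau\Psi}.
\]
The metric on $G$ defined by $1+\tau\Psi$ has sectional curvature at least $-O(|\tau|)$. For an orthonormal basis $\al_1,\al_2$ of a plane we have $|m(\al_1)\wedge m(\al_2)|=O(d_1)$, since this quantity vanishes on $\calZ_1$. Lemmas \ref{lem:cheeger}(a) and \ref{lem:Z1} therefore give a constant $c>0$ such that, for all small $s$ and $\tau$,
\[
\kappa_{C_{s,\tau}}\geq c\,d_1^2\qquad\text{on }U_1 .
\]

Let $\sigma\in\calZ_1$. Apply Lemma \ref{lem:flats}(b) to the flat of $C_s$ from Lemma \ref{lem:Z1}, with its parameters translated so that $\sigma$ occurs at the origin. We obtain a flat of $C_{s,\tau}$ whose covectors $\al_1,\al_2$ span $\sigma$ at the origin, and span planes of $\calZ_1$ everywhere. In particular $\kappa_{C_{s,\tau}}$ vanishes on $\calZ_1$. The covector $\al_j$ belongs to the $j$-th factor and has momentum $\xi(t_1+t_2)$, where $\xi'=\tau\calX(\xi)$ by \eqref{eq:euler}.

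Along this flat $D_1(\al_i,\al_j)=0$, by \eqref{eq:annihilate}. The only nonzero component of $D_3$ is $D_3(\al_1,\al_2)=-\lambda_1(\xi(t_1+t_2))^2$. So by \eqref{eq:first}, the first variation of $\kappa_{C_{s,\tau}}(\sigma)$ is
\begin{equation}\label{eq:variations}
0\ \text{ in the direction }D_1,\qquad \tau^2\,\calX\calX(\lambda_1^2)\ \text{ in the direction }D_3 .
\end{equation}

The family $C_{s,\tau}-\eps D_1+\eps^2D_2$ thus has a reduced second variation $V_{s,\tau}$ on $\calZ_1$, which is continuous in $(\sigma,s,\tau)$. Proposition \ref{prop:gain}, with $T+1$ in place of $T$, says that $V_{0,0}\geq\lambda_1^2+\lambda_2^2$. By Lemma \ref{lem:drift} and compactness,
\begin{equation}\label{eq:positive}
V_{s,\tau}+\eta\,\calX\calX(\lambda_1^2)>0\qquad\text{on }\calZ_1
\end{equation}
for all $(s,\tau)$ near $(0,0)$.

Fix a small $s\neq0$. By the proof of Theorem \ref{thm:B} and Lemma \ref{lem:cheeger}(a), $\kappa_{C_{s,0}}$ has a positive lower bound outside $U_1$. Fix $\tau\neq0$ so small that the same holds for $\kappa_{C_{s,\tau}}$. Then $\kappa_{C_{s,\tau}}>0$ on $\calG\setminus\calZ_1$. Consider
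\[
C^\eps=C_{s,\tau}-\eps D_1+\eps^2\Big(D_2+\frac{\eta}{\tau^2}\,D_3\Big).
\]
Adding a term $\eps^2D$ to a family adds the first variation in the direction $D$ to its reduced second variation. By \eqref{eq:variations}, the reduced second variation of $C^\eps$ is the left hand side of \eqref{eq:positive}. Lemma \ref{lem:schur} gives $\kappa_{C^\eps}>0$ on a fixed neighborhood of $\calZ_1$ for small $\eps\neq0$. Outside this neighborhood, $\kappa_{C^\eps}>0$ for small $\eps$ by compactness. So $C^\eps$ has positive sectional curvature.

The tensors $D_0,\dots,D_3$ are mixed. By Lemma \ref{lem:mixed}, both projections are Riemannian submersions from $C^\eps$ onto the cometric
\[
(T+2)|u|^2+\tau\ip{\Psi m(u)}{m(u)}
\]
of $\CP^2$. The number $\tau$ can be taken arbitrarily small, so after rescaling by $T+2$ the base is as close as we wish to the Fubini--Study metric.
\end{proof}

\end{document}
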